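\documentclass{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}{Corollary}
\renewcommand{\themaincor}{\Alph{maincor}}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\V}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

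\title[Nilpotent fundamental groups and dimension]{Nilpotent fundamental groups and the dimension of manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an open $n$-manifold with nonnegative Ricci curvature and sublinear diameter growth. We determine, for every finitely generated torsion-free nilpotent group that is not abelian, the values of $n$ for which it can be the fundamental group of $M$.

We first prove that $n\ge 2+\sum_j(2j-1)^2k_j$, where $k_j$ is the rank of the $j$-th lower central quotient. In particular, $\pi_1(M)$ is virtually abelian when $n\le 12$. This answers a question of Navarro, Pan and Zhu.

We then show that every dimension allowed by this inequality occurs, even with positive Ricci curvature.
\end{abstract}

\maketitle

\section{Introduction}

Nonnegative Ricci curvature allows more fundamental groups on open (complete and noncompact) manifolds than on closed ones. In the closed case, $\pi_1(M)$ is virtually abelian by Cheeger--Gromoll \cite{CG}. In the open case, its finitely generated subgroups are virtually nilpotent by Milnor \cite{Mil} and Gromov \cite{Gro}, and Wei \cite{Wei} showed that every finitely generated torsion-free nilpotent group occurs. Wei's manifolds have large dimension. They also have \emph{sublinear diameter growth}:
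\begin{equation}\label{sublinear}
\diam(\partial B_R(p))=o(R)\quad\text{as }R\to\infty,
\end{equation}
where the diameter is measured in $M$. We ask how much of the dimension is necessary.

\begin{problem}\label{problem}
Given a finitely generated torsion-free nilpotent group $\Gamma$ that is not abelian, what is the least dimension of an open manifold with $\Ric\ge0$, sublinear diameter growth and fundamental group $\Gamma$?
\end{problem}

Write $\Gamma_1=\Gamma$ and $\Gamma_{j+1}=[\Gamma,\Gamma_j]$. Let $s$ be the step of $\Gamma$, let $k_j$ be the rank of $\Gamma_j/\Gamma_{j+1}$, and let $k=\sum k_j$. Volume comparison gives $n\ge1+\sum jk_j$ even without (\ref{sublinear}); see Anderson \cite{And}. The best bound we know of is due to Navarro, Pan and Zhu \cite{NPZ}, and builds on Pan's study of equivariant asymptotic cones \cite{Pan}:

\begin{thm}\label{NPZ}
Let $M^n$ be an open manifold with $\Ric\ge0$ and sublinear diameter growth. If $\pi_1(M)$ contains a torsion-free nilpotent group of rank $k$ and step $s\ge2$, then $n\ge4s(s-1)+k+1$.
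\end{thm}

For the integral Heisenberg group this reads $n\ge12$. The same authors gave an example of dimension $13$, and the first open problem of \cite{NPZ} asks whether there is one of dimension $12$.

We solve Problem \ref{problem} in terms of the number
$$Q(\Gamma)=\sum_{j=1}^s(2j-1)^2k_j .$$

\begin{mainthm}\label{main}
Let $M^n$ be an open manifold with $\Ric\ge0$ and sublinear diameter growth. If $\pi_1(M)$ contains a torsion-free nilpotent group $\Lambda$ that is not abelian, then
$$n\ge Q(\Lambda)+2 .$$
\end{mainthm}

Since $k_1\ge2$ and $k_2\ge1$ for such a group, the question in \cite{NPZ} has a negative answer:

\begin{maincor}
An open manifold of dimension at most $12$ with $\Ric\ge0$ and sublinear diameter growth has virtually abelian fundamental group.
\end{maincor}

The bound is attained for every group:

\begin{mainthm}\label{example}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group that is not abelian. For each $n\ge Q(\Gamma)+2$, there is an open $n$-manifold with $\Ric>0$, sublinear diameter growth and fundamental group $\Gamma$.
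\end{mainthm}

\begin{rem}
Theorem \ref{main} improves Theorem \ref{NPZ} for every group. The least dimension in which step $s\ge2$ occurs is $\frac13s(4s^2-1)+3$, attained when $k_1=2$ and $k_2=\dots=k_s=1$. For $s=2,3,4$ this is $13,38,87$, while Theorem \ref{NPZ} gives $12,29,54$. The second problem of \cite{NPZ}, whether (\ref{sublinear}) can be dropped, is not settled here.
\end{rem}

The number $Q$ can be read off from a model. For a metric $dr^2+\sum r^{2a_i}\theta_i^2$, nonnegativity of the radial Ricci curvature means $\sum(2a_i-1)^2\le n-1$, and the $j$-th layer of $\Gamma$ requires $k_j$ exponents with $a_i\le1-j$. The radial inequality is also the basis of \cite{NPZ}, where it is applied on asymptotic cones. It does not exclude $n=Q+1$ by itself. To treat that case we prove the inequality on $M$, with an error of size $(\diam\partial B_R/R)^{1/2}$ at scale $R$, and we show that these errors are summable.

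The proof of summability resembles an argument of Ye \cite{Ye}. He selects scales by a slope lemma, blows down at those scales, and uses the fact that a limit space of large dimension must have fast volume growth. We apply the slope lemma to a combination of diameter growth and orbit growth. If the diameter grew almost linearly, then at the selected scales we would find a limit of dimension at least two whose small balls have too much volume.

Section 2 measures the orbit growth by convex bodies in the Lie algebra of $\Gamma$ and constructs an equivariant map. Section 3 proves the radial inequality (Proposition \ref{riccati}). Section 4 contains the slope argument (Proposition \ref{decay}) and the proof of Theorem \ref{main}. In Section 5 we prove Theorem \ref{example} by optimizing Wei's construction.

\tableofcontents

\section{Orbit growth and an equivariant map}

Until the proof of Theorem \ref{main}, $M^n$ is an open manifold with $\Ric\ge0$ satisfying (\ref{sublinear}), and $\Gamma=\pi_1(M,p)$ is itself finitely generated, torsion-free and nilpotent of step $s\ge2$. We write $Q=Q(\Gamma)$. Let $\pi:(\widetilde M,\tilde p)\to(M,p)$ be the universal cover, and put
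$$|\gamma|=d(\tilde p,\gamma\tilde p),\qquad \Gamma(R)=\{\gamma: |\gamma|\le R\},\qquad D(R)=\sup_{t\le R}\diam\partial B_t(p).$$
Let $r=d(p,\cdot)$ and fix a unit speed ray $\sigma$ from $p$. Then $D(R)=o(R)$, and every $x\in M$ is within $D(r(x))$ of $\sigma(r(x))$. Positive constants $c,C$ may depend on $(M,p)$ but never on the scale $R$. Constants $c_n,C_n$ depend only on $n$.

We recall some standard consequences of $\Ric\ge0$. Let $V(t)=\V B_t(p)$, and let $a(t)$ be the area of the part of $\partial B_t(p)$ outside the cut locus. By Bishop--Gromov comparison and noncompactness,
\begin{equation}\label{area}
c_n\frac{V(t)}t\le a(t)\le n\frac{V(t)}t,\qquad \frac{\V B_\ell(x)}{\ell}\le C_n\frac{\V B_{\ell'}(x)}{\ell'}\quad(\ell\le\ell').
\end{equation}
Also $\#\Gamma(2R)\le C_n\#\Gamma(R)$. Counting preimages gives, for $f\ge0$ and $\pi(\tilde x)=x$,
\begin{equation}\label{cover}
c_n\fint_{B_\ell(\tilde x)}f\circ\pi\le\fint_{B_\ell(x)}f\le C_n\fint_{B_{2\ell}(\tilde x)}f\circ\pi
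\end{equation}
(cf. \cite{KW}). For compactly supported $\phi$, Bochner's formula gives
\begin{equation}\label{bochner}
\int\phi^2|\nabla^2f|^2\le C_n\int\big(\phi^2(\Delta f)^2+|\nabla\phi|^2|\nabla f|^2\big).
\end{equation}
We use the scale invariant Poincar\'e inequality on balls \cite{Bus}. Finally, every ball $B_R$ has a \emph{good cutoff}: a smooth $0\le\chi\le1$, equal to $1$ on $B_R$ and supported in $B_{2R}$, with $R|\nabla\chi|+R^2|\Delta\chi|\le C_n$ \cite{CC}.

The first lemma is an argument of Sormani \cite{Sor}, in the form used in \cite{NPZ24}.

\begin{lem}\label{bisect}
For every $c>0$ there is an integer $m$ such that, for large $R$, each element of $\Gamma(R)$ is a product of $m$ elements of $\Gamma(cR)$.
\end{lem}

\begin{proof}
Let $\delta=\delta(n)>0$ be small, let $T=|\gamma|$ be large, and let $z$ be the midpoint of a minimal geodesic from $\tilde p$ to $\gamma\tilde p$. Suppose $r(\pi z)\ge(\frac12-\delta)T$. The point $\sigma(r(\pi z)+2\delta T)$ has a lift $x$ with $d(x,z)\le3\delta T$, and
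$$d(x,\tilde p)+d(x,\gamma\tilde p)-T\ge2r(\pi x)-T\ge2\delta T .$$
The Abresch--Gromoll excess estimate \cite{AG} bounds the left side by $C_n\delta^{n/(n-1)}T$, a contradiction. Hence $d(z,g\tilde p)<(\frac12-\delta)T$ for some $g\in\Gamma$, and both $g$ and $g^{-1}\gamma$ lie in $\Gamma((1-\delta)T)$. Now iterate.
\end{proof}

Let $N$ be the simply connected nilpotent Lie group containing $\Gamma$ as a lattice, and let $\fn=\fn_1\supset\fn_2\supset\cdots$ be the lower central series of its Lie algebra. Thus $k_j=\dim\fn_j/\fn_{j+1}$. Set $K_j=k_1+\dots+k_j$. Let $\cK_R\subset\fn$ be the convex hull of $\log\Gamma(R)$. For large $R$ it is a symmetric convex body. Let $\cK_R^j$ be the image of $\cK_R\cap\fn_j$ in $\fn_j/\fn_{j+1}$. On this quotient we fix a Euclidean metric, with unit ball $\mathcal B_j$ and volume $|\cdot|$.

\begin{lem}\label{bodies}
For all large $R$:
\begin{enumerate}
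\item $m\cK_R\subset\cK_{mR}$ for every positive integer $m$;
\item $\cK_{2R}\subset C\cK_R$ and $[\cK_R,\cK_R]\subset C\cK_R$;
\item $\cK^j_R\supset cR^j\mathcal B_j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) holds because $\log\gamma^m=m\log\gamma$.

(2) The operator $\mathrm{ad}_{\log g}=\log\mathrm{Ad}_g$ is a universal polynomial of degree less than $s$ in $\mathrm{Ad}_g$, and $\mathrm{Ad}_g^l\log h=\log(g^lhg^{-l})$. So $[\cK_R,\cK_R]\subset C\cK_{2sR}$. With $c=(2s)^{-s}$, all iterated brackets of elements of $\cK_{cR}$ therefore lie in $C\cK_R$. Lemma \ref{bisect} and the Baker--Campbell--Hausdorff formula give the first inclusion, and the second follows.

(3) By (1), a fixed basis of $\fn$ lies in $CR^{-1}\cK_R$. By (2), its brackets of length $j$ lie in $CR^{-j}\cK_R$. They span $\fn_j$ modulo $\fn_{j+1}$.
\end{proof}

We measure the excess over the growth in (3) by
$$e_j(R)=\log\frac{|\cK_R^j|}{R^{jk_j}},\qquad e(R)=\sum_j(2j-1)e_j(R).$$
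Each $e_j$ is bounded below, and has bounded oscillation on the intervals $[R,2R]$.

An \emph{$R$-basis} is a basis $\xi_1,\dots,\xi_k$ of $\fn^*$ that is orthonormal for the Euclidean structure given by the John ellipsoid of $\cK_R$, and whose first $K_j$ members annihilate $\fn_{j+1}$ for every $j$. In these coordinates $\cK_R$ is comparable to the unit ball, and by (2) the structure constants are bounded independently of $R$.

If $u:\widetilde M\to N$ satisfies $u(\gamma x)=\gamma u(x)$, then $\omega=u^{-1}du$ descends to an $\fn$-valued $1$-form on $M$. Given an $R$-basis, we write $\omega_a=\xi_a\circ\omega$.

\begin{prop}\label{map}
There is a smooth equivariant map $u:\widetilde M\to N$ such that, for every $L\ge2$ and all large $R$, we have $\log u\in C_L\cK_R$ on $B_{20LR}(\tilde p)$, and
$$R|\omega_a|\le C_L,\qquad R^4\fint|\nabla\omega_a|^2\le C_L\qquad\text{on }\{R/20\le r\le20LR\}.$$
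\end{prop}

\begin{proof}
We use the center of mass of Buser--Karcher \cite{BK}. For a finitely supported probability measure $\mu$ on $N$, it is the point $b$ with $\int\log(b^{-1}g)\,d\mu(g)=0$. In exponential coordinates this equation reads $\log b=\int\log g\,d\mu+(\text{bracket terms})$. Solving it modulo $\fn_2,\fn_3,\dots$ in turn shows that $b$ exists and is unique. It also shows that $\log b$ is a polynomial of bounded degree in the moments of $\log g$ and the structure constants. By uniqueness, $b$ is equivariant under left translations.

For $i\ge0$, let $\chi_i$ and $\tilde\chi_i$ be good cutoffs of $B_{2^i}(p)$ and $B_{2^{i+2}}(\tilde p)$, and let $\chi_{-1}=0$. Put
$$m_\gamma(x)=\sum_{i\ge0}(\chi_i-\chi_{i-1})(\pi x)\,\frac{\tilde\chi_i(\gamma^{-1}x)}{\sum_{g\in\Gamma}\tilde\chi_i(g^{-1}x)},$$
and let $u(x)$ be the center of mass of $\sum_\gamma m_\gamma(x)\delta_\gamma$. This map is smooth and equivariant.

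Where $r\circ\pi\le2^{i+1}$, the $i$-th denominator is at least $\#\Gamma(2^i)$ and has at most $\#\Gamma(2^{i+4})$ nonzero terms. Hence
$$\sum_\gamma\big(R|\nabla m_\gamma|+R^2|\Delta m_\gamma|\big)\le C\qquad\text{where }r\circ\pi\ge R/100.$$
On $B_{50LR}(\tilde p)$ only elements of $\Gamma(C_LR)$ contribute. So the coordinates $U_a=\xi_a(\log u)$ are bounded by $C_L$ on this ball, and satisfy $R|\nabla U_a|+R^2|\Delta U_a|\le C_L$ at its points with $r\circ\pi\ge R/100$. Now (\ref{bochner}) bounds the averages of $R^4|\nabla^2U_a|^2$. The forms $\omega_a$ are combinations of the $dU_b$ whose coefficients are polynomials in $U$, of bounded degree and with bounded coefficients. The estimates follow on $\widetilde M$, and (\ref{cover}) transfers them to $M$.
\end{proof}

Let $\Omega_j$ be the $K_j$-form on $M$ obtained by pulling back a fixed volume form of $\fn/\fn_{j+1}$ by $\omega$. Define
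$$W_j(t)=\fint_{\partial B_t(p)}|dr\wedge\Omega_j|^2,\qquad \Phi_j(t)=\prod_{i\le j}\big(|\cK_t^i|\,t^{-k_i}\big)^2 ,$$
where the average is taken outside the cut locus. The form $\Omega_j$ is a constant multiple of $\omega_1\wedge\dots\wedge\omega_{K_j}$, and the constant is comparable in absolute value to $\prod_{i\le j}|\cK_R^i|$. Therefore $W_j\le C\Phi_j$.

\section{The radial inequality on large annuli}

Fix $L\ge2$ and let $R$ be large. In this section we divide distances by $R$ and normalize the volume so that $\V B_1(p)=1$. The functions $a,D,e,W_j,\Phi_j$ keep their original meaning. Put
$$\epsilon=\frac{D(100LR)}R,\qquad \cA=\{\tfrac1{10}\le r\le10L\},\qquad \cA^+=\{\tfrac1{20}\le r\le20L\}.$$
Then $\epsilon\to0$ as $R\to\infty$. Constants $c_L,C_L$ may depend on $L$ and on a fixed test function $\zeta$. We write $X\approx Y$ if $|X-Y|\le C_L\sqrt\epsilon$ for numbers, and if $\|X-Y\|_{L^2(\cA)}\le C_L\sqrt\epsilon$ for functions or tensors.

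\subsection{Smoothing the distance function}

We use the parabolic approximation of Colding--Naber \cite{CN}.

\begin{lem}\label{rho}
There is a smooth function $\rho$ with $|\nabla\rho|\le1$ such that, on $\cA^+$,
$$|\rho-r|\le C_L\epsilon,\qquad|\Delta\rho|\le C_L,\qquad|\nabla\Delta\rho|\le C_L\epsilon^{-1/2},$$
$$\int_{\cA^+}\big(1-|\nabla\rho|^2+|\nabla\rho-\nabla r|^2\big)\le C_L\epsilon,\qquad\int_{\cA^+}|\nabla^2\rho|^2\le C_L.$$
\end{lem}

\begin{proof}
Choose a smooth convex $\chi$ that is constant near $0$ and has $\chi(t)=t$ for $t\ge\frac1{100}$. Let $\rho_t$ be the heat flow of $\chi(r)$, and set $\rho=\rho_\epsilon$. Then $|\nabla\rho_t|\le1$, and $\partial_t\rho_t=\Delta\rho_t\le C_n$ by Laplacian comparison. The Busemann function $\beta=\lim(t-d(\cdot,\sigma(t)))$ is subharmonic. It satisfies $\beta\le r\le\chi(r)$ everywhere, and $\beta\ge r-\epsilon$ where $r\le100L$. Hence
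$$r-\epsilon\le\rho_t\le r+C_nt\qquad\text{on }\{\tfrac1{100}\le r\le100L\}.$$
The function $v=C_n+1-\Delta\rho_t$ is a positive solution of the heat equation. On this annulus its average over $t\in[2\epsilon,3\epsilon]$ is bounded. Since $t^{n/2}v$ is nondecreasing \cite{LY}, $v$ is bounded there for $t\in[\epsilon/2,2\epsilon]$. The local gradient estimate \cite{SZ}, on balls of radius $\sqrt\epsilon$, then bounds $\nabla\Delta\rho$. The Hessian bound follows from (\ref{bochner}).

The remaining integrand equals $2\langle\nabla r,\nabla(r-\rho)\rangle\ge0$. Multiply it by a cutoff, and integrate by parts using the nonnegative function $\rho-r+\epsilon\le C_L\epsilon$ and the inequality $\Delta r\le(n-1)/r$.
\end{proof}

Put $H(t)=\Delta\rho(\sigma(t))$ and $P=\sqrt\epsilon+|\nabla\rho-\nabla r|$. Then $P\approx0$ and $1-|\nabla\rho|^2\le2P$. On $\cA$, the functions $\Delta\rho$, $H(r)$ and $H(\rho)$ differ pointwise by at most $C_L\sqrt\epsilon$. Let $\alpha>0$ solve $\alpha'=H\alpha$, and set $d\nu=d\V/\alpha(\rho)$. The divergence of $\nabla\rho$ with respect to $\nu$ satisfies
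\begin{equation}\label{div}
|\dv_\nu\nabla\rho|=\big|\Delta\rho-H(\rho)|\nabla\rho|^2\big|\le C_LP .
\end{equation}

To fix the free constant in $\alpha$, start with $\alpha(1)=1$ and let $a_R(t)=Ra(Rt)/V(R)$ be the rescaled area. Let $\phi$ be Lipschitz on $[\frac1{10},10L]$ and zero at the endpoints. Integrating $\dv_\nu(\phi(r)\nabla\rho)$ gives
$$\Big|\int\phi'\,\frac{a_R}\alpha\,dt\Big|\le C_L\sqrt\epsilon\,\sup|\phi'|.$$
By duality, $a_R/\alpha$ is $C_L\sqrt\epsilon$-close in $L^1$ to its mean. The mean lies between $c_L$ and $C_L$ by (\ref{area}), and we multiply $\alpha$ by it. From now on
\begin{equation}\label{alpha}
\int_{1/10}^{10L}|a_R-\alpha|\,dt\approx0,\qquad\int_\cA f(r)\,d\nu\approx\int_{1/10}^{10L}f\,dt\quad\text{if }|f|\le C_L .
\end{equation}
As $\alpha$ is $C_L$-Lipschitz, (\ref{area}) also gives $c_n\le a_R/\alpha\le C_n$ on $[\frac18,8L]$ for large $R$.

The aim of this section is the following inequality.

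\begin{prop}\label{riccati}
There is a function $\cE$, independent of $L$ and with $|\cE-e|\le C$, such that the following holds. For every $L\ge2$, every $0\le\zeta\in C_c^\infty((\frac14,4L))$ and all large $R$, there is a measurable symmetric tensor $A$ on $\cA$ with $|A|\le C$, $A\le\frac12(g-dr^2)$ and
\begin{align*}
\int\frac{\zeta(r)}r\,|r\nabla^2\rho-A|^2d\nu\le{}&\frac{n-1-Q}4\int\frac\zeta t\,dt+\int\zeta'(t)\,\cE(Rt)\,dt\\
&-\int(t\zeta')'\log a(Rt)\,dt+C_L\sqrt\epsilon .
\end{align*}
\end{prop}

\subsection{Radial functions and nondegeneracy}

\begin{lem}\label{radial}
Let $f$ be smooth on $\cA^+$ with $|f|\le C_L$ and $\int_{\cA^+}|\nabla f|^2\le C_L$. Then there is a piecewise linear function $\bar f$ on $[\frac1{15},15L]$ with
$$f\approx\bar f(r)\approx\bar f(\rho),\qquad|\bar f(t)-\bar f(t')|\le C_L|t-t'|^{1/2},\qquad\int_\cA|\nabla(\bar f\circ\rho)|^2\le C_L .$$
The map $f\mapsto\bar f$ is linear, preserves constants and preserves nonnegativity.
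\end{lem}

\begin{proof}
The ball $B^l=B_{3\epsilon}(\sigma(l\epsilon))$ contains $\{|r-l\epsilon|\le\epsilon\}$ and lies in $\{|r-l\epsilon|\le3\epsilon\}$. So these balls have bounded overlap, and their volumes are comparable to $\epsilon$. Let $\bar f(l\epsilon)$ be the average $f_l$ of $f$ on $B^l$, and interpolate linearly. The Poincar\'e inequality gives
$$\sum_l\int_{B^l}|f-f_l|^2\le C_L\epsilon^2,\qquad\text{hence}\qquad\sum_l|f_{l+1}-f_l|^2\le C_L\epsilon .$$
Thus $f\approx\bar f(r)$ and $\int|\bar f'|^2\le C_L$, which gives the H\"older bound. The assertions about $\rho$ follow because $|\rho-r|\le C_L\epsilon$ and $\bar f'$ is constant on intervals of length $\epsilon$.
\end{proof}

By Proposition \ref{map} and Lemma \ref{rho}, this applies to $|d\rho\wedge\omega_1\wedge\dots\wedge\omega_{K_j}|^2$. Call the resulting function $J_j$. The next lemma is related to the description of asymptotic cones in \cite{NPZ}; we give a direct proof.

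\begin{lem}\label{nondeg}
For large $R$, we have $J_j\ge c_L$ on $I=[\frac18,8L]$. In particular $k\le n-1$.
\end{lem}

\begin{proof}
Suppose that $J_j(t_i)\to0$ along a sequence $R_i\to\infty$, with $t_i\in I$ and $t_i\to t$. We pass to subsequences freely. Let $q_i=\sigma(t_i)$, and let $\tilde q_i$ be the corresponding point on the lift of $\sigma$ from $\tilde p$.

Put $\omega_0=d\rho$ and apply Lemma \ref{radial} to the entries of $(\langle\omega_a,\omega_b\rangle)_{0\le a,b\le K_j}$. We obtain a positive semidefinite matrix function. Its determinant differs from $J_j$ by $o(1)$ in $L^2$, hence uniformly, by the H\"older bound. So there is a unit vector $(c_a)$, depending on $i$, such that $\theta=\sum c_a\omega_a$ satisfies
$$\fint_{B_\delta(q_i)}|\theta|^2\le C_L\sqrt\delta+o(1)$$
for every fixed small $\delta$. Since $|\nabla\rho|\approx1$, the functional $\xi=\sum_{a\ge1}c_a\xi_a$ has norm at least $c_L$.

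On $B_\delta(\tilde q_i)$ consider
$$F(x)=\xi\big(\log(u(\tilde q_i)^{-1}u(x))\big)+c_0\,\rho(\pi x).$$
It is $C_L$-Lipschitz, and $|dF-\theta|\le C_L\delta$. By (\ref{cover}) and the Poincar\'e inequality, its mean oscillation is at most $C_L\delta^{5/4}+o(1)$. If $F$ differs from its mean by $\lambda\delta$ at a point of $B_{\delta/2}(\tilde q_i)$, then volume comparison bounds the mean oscillation below by $c_L\lambda^{n+1}\delta$. Put $\kappa=1/(4n+4)$ and $\xi'=\xi\circ\mathrm{Ad}_{u(\tilde q_i)^{-1}}$. The norm of $\xi'$ lies between $c_L$ and $C_L$. Comparing $F(\gamma\tilde q_i)$ with $F(\tilde q_i)$, we get
\begin{equation}\label{flat}
|\xi'(\log\gamma)|\le C_L\delta^{1+\kappa}+o(1)\qquad\text{if }d(\gamma\tilde q_i,\tilde q_i)<\delta/2 .
\end{equation}

Now let $(R_i^{-1}\widetilde M,\tilde p,\Gamma)\to(Y,y,G)$ in the equivariant Gromov--Hausdorff sense \cite{FY}, with $\tilde q_i\to q$. Then $Y/G=[0,\infty)$, and $G$ is nilpotent. We use three results of \cite{CN}:
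\begin{itemize}
\item $G$ is a Lie group;
\item for some $m$, the points all of whose tangent cones are $\R^m$ are dense in $Y$;
\item tangent cones taken along a common sequence of scales vary continuously in the interior of a limit geodesic.
\end{itemize}

In the $R_i$-bases, the structure constants converge to those of a simply connected nilpotent group $N_\infty$, and $\xi'$ converges to a functional $\xi_\infty\ne0$. The sets $\log\Gamma(bR_i)$ are uniformly bounded for fixed $b$, and $\log\Gamma(R_i/b)\subset b^{-1}\cK_{R_i}$ for positive integers $b$. By the Arzel\`a--Ascoli argument, the inclusions $\Gamma\subset N$ subconverge to a continuous homomorphism $\varphi:G\to N_\infty$. It is trivial on the isotropy group $G_y$.

By Lemma \ref{bisect}, $G$ is generated by the elements that move $y$ by less than any given amount. So $G$ equals the open subgroup $G_0G_y$, and $\varphi(G)=\varphi(G_0)$ is the exponential of a subalgebra. This subalgebra is the whole Lie algebra, because the convex hulls $\cK_{R_i}$ contain the unit ball. Hence there is a one-parameter subgroup $g_\tau$ of $G$ with $\xi_\infty(\log\varphi(g_\tau))=\tau$. For $\ell(\tau)=d(g_\tau q,q)$ and small $\tau>0$, (\ref{flat}) gives
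\begin{equation}\label{snow}
\tau\le C_L\,\ell(\tau)^{1+\kappa}.
\end{equation}

The limit of the lifted ray meets every orbit. So it contains a dense set of points with tangent cone $\R^m$, and by continuity every tangent cone at $q$ is $\R^m$. Given $\tau_l\to0$, blow up $(Y,q,G)$ by $1/\ell(\tau_l)$. The limit group is nilpotent and acts on $\R^m$ with quotient $\R$, so its orbits are parallel hyperplanes.

This group consists of translations. Indeed, its identity component is a connected nilpotent group of Euclidean isometries, hence abelian. It is transitive on each hyperplane, so it is the group of translations along them. Any element acts on these translations both orthogonally and unipotently, and thus has trivial linear part.

Therefore $\ell(2\tau)/\ell(\tau)\to2$ as $\tau\to0$. So $\ell(2^{-l})=2^{-l+o(l)}$, which contradicts (\ref{snow}).
\end{proof}

\subsection{Proof of Proposition \ref{riccati}}

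We first define $\cE$. By the definition of $J_j$, there is a constant $\Lambda_j$, comparable to $\Phi_j(R)$, with
$$\int_I|W_j(Rt)/\Lambda_j-J_j(t)|\,dt\approx0.$$
Lemma \ref{nondeg} with $L=2$ yields $c_0>0$ such that $\{t\in I: W_j(Rt)<c_0\Phi_j(Rt)\}$ has measure $O(\sqrt\epsilon)$. Applying this at boundedly many scales between $R$ and $LR/2$ gives the same conclusion for every $L$, with the same $c_0$. Set
$$\lambda_0=0,\qquad\lambda_j=\tfrac12\log\max(W_j,c_0\Phi_j).$$
Then $|\lambda_j-\frac12\log\Phi_j|\le C$, and
\begin{equation}\label{lambda}
\int\zeta'(t)\lambda_j(Rt)\,dt\approx\frac12\int\zeta'\log J_j\,dt .
\end{equation}
The function
$$\cE(t)=\sum_j(2j-1)\big(\lambda_j(t)-\lambda_{j-1}(t)-(j-1)k_j\log t\big)$$
satisfies $|\cE-e|\le C$.

Let $\omega_a^T$ be the part of $\omega_a$ orthogonal to $dr$. Choose a measurable flag $E_1\subset\dots\subset E_s\subset dr^\perp$ such that $\dim E_j=K_j$ and $\omega_a^T\in E_j$ for $a\le K_j$. Let $\Pi_j$ be the orthogonal projection onto $E_j$, put $\Pi_0=0$, and define
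$$2A=g-dr^2-\sum_j(2j-1)(\Pi_j-\Pi_{j-1}).$$
Then $A\le\frac12(g-dr^2)$ and $|A|^2=\frac14(n-1-k)+\sum(j-1)^2k_j$. In the integrals below, we may exchange $r$ and $\rho$ in the arguments of $\zeta$ and $t\zeta$ at a cost of $C_L\epsilon$.

\begin{claim}\label{claim1}
We have $\int\zeta\,\nabla^2\rho(\nabla r,\nabla r)\,d\nu\approx0$, and
\begin{align*}
\int\zeta\,\Delta\rho\,d\nu&\approx-\int\zeta'\log a(Rt)\,dt,\\
\int r\zeta\,|\nabla^2\rho|^2d\nu&\le-\int(t\zeta)''\log a(Rt)\,dt+C_L\sqrt\epsilon .
\end{align*}
\end{claim}

\begin{claim}\label{claim2}
We have $\int\zeta\,\langle\nabla^2\rho,\Pi_j\rangle\,d\nu\approx\int\zeta'(t)\lambda_j(Rt)\,dt$.
\end{claim}

Grant the two claims and expand $|r\nabla^2\rho-A|^2$. The terms containing $a$ add up to $-\int(t\zeta')'\log a(Rt)\,dt$. The terms containing the $\lambda_j$ add up to
$$\int\zeta'(t)\cE(Rt)\,dt-\sum_j(2j-1)(j-1)k_j\int\frac\zeta t\,dt .$$
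The remaining term is $\approx|A|^2\int\zeta\,dt/t$. Since
$$|A|^2-\sum_j(2j-1)(j-1)k_j=\frac{n-1-k}4-\sum_jj(j-1)k_j=\frac{n-1-Q}4,$$
the proposition follows.

\begin{proof}[Proof of Claim \ref{claim1}]
In the first integral we may replace $\nabla r$ by $\nabla\rho$. It then becomes $\frac12\int(1-|\nabla\rho|^2)\dv_\nu(\zeta\nabla\rho)\,d\nu\approx0$. By (\ref{alpha}), the second integral is $\approx\int\zeta H\,dt=-\int\zeta'\log\alpha\,dt$, and $\alpha$ may be replaced by $a_R$, or by its constant multiple $a(Rt)$.

For the third, let $\psi=\rho\,\zeta(\rho)/\alpha(\rho)$. Bochner's formula gives
$$\int\psi|\nabla^2\rho|^2\le\frac12\int(|\nabla\rho|^2-1)\Delta\psi+\int\Delta\rho\,\dv(\psi\nabla\rho).$$
Since $|H'|\le C_L\epsilon^{-1/2}$, we have $|\Delta\psi|\le C_L\epsilon^{-1/2}$. So the first term is $\approx0$ by Lemma \ref{rho}. By (\ref{div}) and (\ref{alpha}), the second is $\approx\int(t\zeta)'H\,dt\approx-\int(t\zeta)''\log a(Rt)\,dt$.
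\end{proof}

\begin{proof}[Proof of Claim \ref{claim2}]
Apply Lemma \ref{radial} to $f_a=\langle\omega_a,d\rho\rangle$, and put
$$\Omega=\bigwedge_{a\le K_j}\big(\omega_a-\bar f_a(\rho)\,d\rho\big).$$
This form is bounded, $\|\nabla\Omega\|_{L^2(\cA)}\le C_L$, and $\Omega\approx\omega_1^T\wedge\dots\wedge\omega_{K_j}^T$. It is also closed. Indeed, $\omega_1,\dots,\omega_{K_j}$ are the pullbacks of a left-invariant coframe on a nilpotent group of dimension $K_j$, on which all left-invariant forms of degrees $K_j$ and $K_j-1$ are closed.

Let $T(v,w)=\langle\iota_v\Omega,\iota_w\Omega\rangle$. Then
$$\iota_{\nabla\rho}\Omega\approx0,\qquad|\Omega|^2\approx J_j(\rho),\qquad T\approx J_j(\rho)\,\Pi_j .$$
By Cartan's formula,
$$\langle d\iota_{\nabla\rho}\Omega,\Omega\rangle=\tfrac12\langle\nabla\rho,\nabla|\Omega|^2\rangle+\langle\nabla^2\rho,T\rangle .$$
Multiply by $\psi=(\zeta/(\alpha J_j))(\rho)$ and integrate. By Lemma \ref{nondeg}, $\psi$ is bounded and $\|\nabla\psi\|_{L^2}\le C_L$. The left side becomes $\int\langle\iota_{\nabla\rho}\Omega,d^*(\psi\Omega)\rangle\approx0$. Hence
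\begin{align*}
2\int\zeta\,\langle\nabla^2\rho,\Pi_j\rangle\,d\nu&\approx\int J_j(\rho)\dv(\psi\nabla\rho)=-\int\zeta\,\langle\nabla\log J_j(\rho),\nabla\rho\rangle\,d\nu\\
&=\int\log J_j(\rho)\,\dv_\nu(\zeta\nabla\rho)\,d\nu\approx\int\zeta'\log J_j\,dt .
\end{align*}
Now use (\ref{lambda}).
\end{proof}

\section{Diameter growth and the dimension estimate}

The errors in Proposition \ref{riccati} tend to zero, but (\ref{sublinear}) gives no rate. The main step toward Theorem \ref{main} is that low dimension forces one.

\begin{prop}\label{decay}
If $n\le Q+1$, then $D(R)\le R^{4/5}$ for all large $R$.
\end{prop}

Our two steps resemble those of \cite{Ye}. The first is a one-interval form of the slope lemma \cite[Lemma 2.1]{Ye}, an idea that goes back to Gromov \cite{Gro}.

\begin{lem}\label{slope}
Let $f$ be locally bounded on $[R_0,\infty)$, with $\limsup_{R\to\infty} f(R)/\log R>\theta$. For each $L>1$ there is a sequence $R_i\to\infty$ with $f(LR_i)-f(R_i)>\theta\log L$.
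\end{lem}

\begin{proof}
Otherwise $f(LR)-f(R)\le\theta\log L$ for all large $R$. Iterating, we get $f(R)\le\theta\log R+C$.
\end{proof}

The second plays the role of \cite[Proposition 2.2]{Ye}. At the scale of the diameter of a sphere, $M$ has at least two dimensions, and so at least quadratic volume growth.

\begin{lem}\label{quadratic}
Let $t_i\to\infty$, $x_i\in\partial B_{t_i}(p)$ and $d_i=\diam\partial B_{t_i}(p)$. If $0<\lambda\le\frac1{10}$ and $0<\ell_i\le\lambda d_i$, then
$$\limsup_{i\to\infty}\frac{\V B_{\ell_i}(x_i)}{\ell_i\,a(t_i)}\le C_n\lambda .$$
\end{lem}

\begin{proof}
By (\ref{area}), we may assume $\ell_i=\lambda d_i$, and we have $\V B_{2d_i}(x_i)\le C_nd_ia(t_i)$. So it suffices to show $\mathfrak m(B_\lambda(x))\le C_n\lambda^2\mathfrak m(B_2(x))$ in each measured limit $(X,x,\mathfrak m)$ of $(d_i^{-1}M,x_i)$.

As $d_i=o(t_i)$, the ray $\sigma$ converges to a line. By the splitting theorem \cite{CC,Gig}, $X=\R\times Z$ with a product measure, and $Z$ satisfies the Bishop--Gromov inequality. The functions $(r-t_i)/d_i$ subconverge to a $1$-Lipschitz function that is arclength on the line. Such a function is the $\R$-coordinate. Hence $x=(0,z)$, and the spheres converge into $\{0\}\times Z$. So $Z$ contains a point $z'$ with $d(z,z')=\frac12$.

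The ball $B_\lambda(z)$ lies in an annulus of width $2\lambda$ about $z'$. Thus $\mathfrak m_Z(B_\lambda(z))\le C_n\lambda\,\mathfrak m_Z(B_1(z))$. The line contributes a second factor of $\lambda$.
\end{proof}

We play this against a lower bound for the volume of small balls, obtained by following a gradient flow as in \cite{CN,KW}. In the setting of Section 3, put
$$E=|\nabla^2\rho-A/r|,\qquad\cD(R)=\int_{\{1/2\le r\le2L\}}rE^2\,d\nu\le C_L .$$

\begin{lem}\label{flow}
There is $C_*=C_*(n)>0$ with the following property. If $L\ge2$, $R_i\to\infty$ and $\cD(R_i)\to\cD_\infty$, then
$$\limsup_{i\to\infty}\log\frac{D(LR_i)}{D(R_i)}\le\frac58\log L+C_*(1+\cD_\infty).$$
\end{lem}

\begin{proof}
Work in the rescaled metric with $R=R_i$, and put $\delta=D(R)/R\le\epsilon$. We may assume $D(LR)>2D(R)$. Then there is $t_*\in(1,L]$ with $\diam\partial B_{t_*}(p)\ge D(LR)/(2R)$. Fix a smooth nonincreasing $\eta$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. On $\cA'=\{0.55\le r\le L+0.95\}$ define
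$$\ell(x)=10\,\delta\sqrt{\rho(x)},\qquad w(x)=\int\eta\Big(\frac{d(x,y)}{\ell(x)}\Big)dy .$$

\begin{claim}\label{claim3}
There is a function $f\ge0$ on $\cA'$ such that
$$\Big\langle\nabla\rho,\nabla\log\frac w{\ell\,\alpha(\rho)}\Big\rangle\ge-f,\qquad\int_{\cA'}f\,d\nu\le C_n\sqrt{\cD_\infty\log 4L}+o(1).$$
\end{claim}

Assume the claim. Let $\Psi_\tau$, $0\le\tau\le L$, be the flow of $\nabla\rho$, started in $S=\{0.6\le r\le0.9\}$. Along it $\rho$ increases at rate $|\nabla\rho|^2\le1$, so the trajectories stay in $\cA'$. By (\ref{div}), the Jacobian of $\Psi_\tau$ with respect to $\nu$ is at least $c_L$. Thus $\int_S\int_0^LP\circ\Psi_\tau\,d\tau\,d\nu\to0$.

Since $\nu(S)\to0.3$, there is $S'\subset S$ with $\nu(S')\ge\frac14$ on which $\int_0^LP\circ\Psi_\tau\,d\tau\to0$ uniformly. On $S'$, the Jacobian is at least $\frac12$, and $r\circ\Psi_\tau=r+\tau+o(1)$. In particular, a given point lies in $\Psi_\tau(S')$ only for $\tau$ in an interval of length $1$. Hence
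$$\int_{S'}\int_0^Lf\circ\Psi_\tau\,d\tau\,d\nu\le2\int_{\cA'}f\,d\nu .$$
So along some trajectory from $S'$, the integral of $f$ is at most
$$\Xi=C_n\sqrt{(1+\cD_\infty)\log4L}.$$

At its starting point $x$, the ball $B_{\ell(x)/2}(x)$ contains $\{|r-r(x)|\le\delta\}$. So $w\ge c_n\ell\alpha(\rho)$ there. The trajectory meets $\partial B_{t_*}(p)$ at a point $x_*$, where
$$\V B_{\ell(x_*)}(x_*)\ge w(x_*)\ge c_n\exp(-\Xi)\,\ell(x_*)\,a_R(t_*).$$
Apply Lemma \ref{quadratic} with $\lambda$ a small dimensional multiple of $\exp(-\Xi)$. For large $i$ it gives $\ell(x_*)>\lambda\diam\partial B_{t_*}(p)$. Since $\ell(x_*)\le11\delta\sqrt L$, we obtain $D(LR)/D(R)\le C_n\sqrt L\exp(\Xi)$. Finally, $\Xi\le\frac18\log4L+C_n(1+\cD_\infty)$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim3}]
Fix $x$, write $\ell=\ell(x)$ and $t=\rho(x)$, and put $h=\rho+(\rho-t)^2/(4t)$. Then $\nabla h(x)=\nabla\rho(x)$. Since $A\le\frac12(g-dr^2)$ and $\ell\le C_L\epsilon$, on $B_\ell(x)$ we have
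$$\nabla^2h\le\Big(\frac1{2t}+2E+C_LP\Big)g,\qquad\Delta h\ge H(t)+\frac1{2t}-C_LP .$$
Let $c_{xy}:[0,1]\to M$ be the minimal geodesic from $x$ to $y$, with unit tangent $v$. Then
$$\langle\nabla h(x),\nabla_xd\rangle+\langle\nabla h(y),\nabla_yd\rangle=d(x,y)\int_0^1\nabla^2h(v,v).$$
Differentiate $w$, use this identity, and integrate by parts in $y$:
$$\langle\nabla\rho,\nabla w\rangle(x)=\int\eta\,\Delta h\,dy+\int\eta'\,\frac{d(x,y)}\ell\Big(\int_0^1\nabla^2h(v,v)-\frac{|\nabla\rho(x)|^2}{2t}\Big)dy .$$
We have $\eta'\le0$ and $w(x)\ge c_n\V B_\ell(x)$. Also $\langle\nabla\rho,\nabla\log(\ell\alpha(\rho))\rangle=(H(t)+\frac1{2t})|\nabla\rho|^2$ at $x$. So the differential inequality holds with
$$f(x)=\fint_{B_\ell(x)}\int_0^1(C_nE+C_LP)(c_{xy}(\tau))\,d\tau\,dy+C_L\fint_{B_\ell(x)}P+C_LP(x).$$

The segment inequality \cite{CC} states that, for a ball $B$ and a function $F\ge0$,
$$\int_{B\times B}\int_0^1F\circ c_{xy}\le C_n\V(B)\int_{2B}F .$$
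Cover $\cA'$ with bounded overlap by balls of radius comparable to $\ell$. On each of them $\ell$ and $\alpha(\rho)$ are almost constant. Summing gives
$$\int_{\cA'}f\,d\nu\le C_n\int_{\{1/2\le r\le2L\}}E\,d\nu+o(1).$$
The claim follows from the Cauchy--Schwarz inequality and (\ref{alpha}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Suppose not. Since $e$ is bounded below, $f=\log D+C_*e$ satisfies $\limsup f(R)/\log R>\frac34$. Fix $L\ge2$. By Lemma \ref{slope}, there are $R_i\to\infty$ with
$$f(LR_i)-f(R_i)>\tfrac34\log L,$$
and we may assume $\cD(R_i)\to\cD_\infty$.

Apply Proposition \ref{riccati} with $\zeta(t)=\zeta_-(t)\zeta_+(t/L)$. Here $\zeta_-$ and $\zeta_+$ are fixed monotone functions: $\zeta_-$ rises from $0$ to $1$ inside $(\frac14,\frac12)$, and $\zeta_+$ falls from $1$ to $0$ inside $(2,4)$. On each transition interval, $(t\zeta')'$ has integral zero and bounded $L^1$ norm, while $\log a$ and $e$ have bounded oscillation. Since $n\le Q+1$, we obtain
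$$\cD(R_i)\le e(R_i)-e(LR_i)+C+o(1),$$
with $C$ independent of $L$. Together with Lemma \ref{flow}, this gives
$$\tfrac34\log L\le\tfrac58\log L+C_*(1+C),$$
which fails for large $L$.
\end{proof}

The last ingredient says that the first two layers cannot both grow at the minimal rate.

\begin{prop}\label{unbounded}
The functions $e_1$ and $e_2$ are not both bounded above.
\end{prop}

\begin{proof}
Suppose they are. Then Lemma \ref{bodies}(3) and convexity give $\cK_R^j\subset CR^j\mathcal B_j$ for $j=1,2$.

Fix a basis $\vartheta_1,\dots,\vartheta_{k_1}$ of the annihilator of $\fn_2$, and put $f_a=\vartheta_a(\log u)$. Then $f_a(\gamma x)=f_a(x)+\vartheta_a(\log\gamma)$. The form $df_a=\vartheta_a\circ\omega$ is bounded, by Proposition \ref{map} and the bound on $\cK_R^1$. The heat flow $\mathsf H_t$ on $\widetilde M$ satisfies
$$|\nabla\mathsf H_tf|^2+\tfrac{2t}n(\Delta\mathsf H_tf)^2\le\sup|\nabla f|^2$$
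by \cite{BL}. So $\mathsf H_tf_a-\mathsf H_tf_a(\tilde p)$ subconverges as $t\to\infty$ to a Lipschitz harmonic function $h_a$ with the same periods as $f_a$. The forms $\theta_a=dh_a$ and the functions $g_a=h_a-f_a$ descend to $M$, and $|g_a|\le C(1+r)$.

We now argue as in \cite{CCM}. For a nontrivial combination $\theta$ of the $\theta_a$, the function $|\theta|^2$ is bounded, subharmonic and not zero. By Li's theorem \cite{Li}, its averages on $B_R(p)$ tend to its supremum. Bochner's formula, tested with a good cutoff, gives
$$R^2\fint_{B_R(p)}|\nabla\theta|^2\to0 .$$
By polarization, the matrix $(\langle\theta_a,\theta_b\rangle)$ tends in mean on $B_R(p)$ to a constant positive definite matrix.

Choose $\xi\in\fn^*$ that vanishes on $\fn_3$ but not on $\fn_2$. By the Maurer--Cartan equation, $d(\xi\circ\omega)=\sum_{a<b}c_{ab}\,df_a\wedge df_b$, with constants $c_{ab}$ not all zero. The bound on $\cK_R^2$ and the Hahn--Banach theorem give $\xi_R\in\fn^*$ that agrees with $\xi$ on $\fn_2$ and is bounded by $CR^2$ on $\cK_R$. Put
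$$\Sigma=\sum_{a<b}c_{ab}\,\theta_a\wedge\theta_b,\qquad\mu=\xi_R\circ\omega+\sum_{a<b}c_{ab}\,(g_a\theta_b-g_b\,df_a).$$
Then $d\mu=\Sigma$, and $|\mu|\le CR$ on $\{R/10\le r\le20R\}$.

Pass to the rescaled setting of Section 3 with $L=2$. Divide $\theta_a$ by $R$, and divide $\Sigma$ and $\mu$ by $R^2$. Now these forms are bounded on $\cA$, and $\nabla\Sigma\to0$ in $L^2(\cA)$. Lemma \ref{radial}, applied to $\langle\theta_a,d\rho\rangle$, gives a bounded function $b$ with $\langle\theta_a,dr\rangle\approx b(r)$. Since $\theta_a$ is coclosed on all of $M$, we have $\int_\cA b(r)\langle\theta_a,dr\rangle=0$. So $\langle\theta_a,dr\rangle\to0$ in $L^2(\cA)$, and the same holds for $\iota_{\nabla r}\Sigma$. For a nonzero $0\le\zeta\in C_c^\infty((\frac12,2))$, it follows that
$$\int\zeta(r)|\Sigma|^2=\int\langle\mu,\ \zeta(r)\,d^*\Sigma-\zeta'(r)\,\iota_{\nabla r}\Sigma\rangle\to0 .$$
But $|\Sigma|^2$ tends in mean to a positive constant, a contradiction.
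\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to our standing assumptions. By Sormani \cite{Sor}, (\ref{sublinear}) implies that $\pi_1(M)$ is finitely generated. So it has a torsion-free nilpotent normal subgroup $\Gamma$ of finite index, and $\Lambda$ is finitely generated. The Lie algebra of $\Lambda$ is that of $\Lambda\cap\Gamma$, a subalgebra of $\fn$. Since
$$Q(\Gamma)=\dim\fn+8\sum_{j\ge2}(j-1)\dim\fn_j,$$
we have $Q(\Lambda)\le Q(\Gamma)$. Moreover $\Gamma$ is not virtually abelian.

Let $\widehat M=\widetilde M/\Gamma$. Each asymptotic cone of $\widehat M$ carries a finite group of isometries that fixes the base point and has quotient $[0,\infty)$. So it is a finite union of rays from the base point. A noncompact Ricci limit space with a finite distance sphere is a half line or a line \cite[Appendix]{Ye}. Thus the cone is $([0,\infty),0)$ or $(\R,0)$. The set of asymptotic cones is connected, so only one of the two occurs. If it were the line, then $\widehat M$ would be the product of $\R$ and a closed manifold (see \cite[Section 2]{Ye}), and $\Gamma$ would be virtually abelian. Hence it is the half line, which means that $\widehat M$ satisfies (\ref{sublinear}). We replace $M$ by $\widehat M$.

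Suppose now that $n\le Q+1$. Choose $0\le\zeta\in C_c^\infty((\frac12,2))$ with $\sum_{i\in\mathbb Z}\zeta(2^{-i}t)=1$. Apply Proposition \ref{riccati} with $L=2$ at the scales $R=2^i$, $i_0\le i\le i_1$, where $i_0$ is large and fixed. By Proposition \ref{decay}, the errors are at most $C2^{-i/10}$. Adding the inequalities and writing $Z(t)=\sum_{i=i_0}^{i_1}\zeta(2^{-i}t)$, we find
$$0\le\int Z'\,\cE\,dt-\int(tZ')'\log a\,dt+C .$$
The derivative $Z'$ is supported in $[2^{i_0-1},2^{i_0}]\cup[2^{i_1},2^{i_1+1}]$. As in the proof of Proposition \ref{decay}, the right side is at most $e(2^{i_0})-e(2^{i_1})+C$. So $e$ is bounded above. Since every $e_j$ is bounded below, both $e_1$ and $e_2$ are bounded above. This contradicts Proposition \ref{unbounded}.
\end{proof}

\section{Examples of the least dimension}

We use Wei's ansatz \cite{Wei}. For the Heisenberg group, an example of dimension $13$ of this form is given in \cite{NPZ}.

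\begin{proof}[Proof of Theorem \ref{example}]
Put $m=n-1-k$, so that $m>4\sum j(j-1)k_j$. Choose a complement $V_j$ of $\fn_{j+1}$ in $\fn_j$ and an inner product $g_j$ on it. For small $\delta,\lambda>0$, set
$$b_j=j(1+\delta)-1,\qquad h_j=\lambda^{j-1}(1+r^2)^{-b_j/2},\qquad f=r(1+r^2)^{-1/4}.$$
The left-invariant metrics $\hat g_r=\sum h_j^2g_j$ descend to $\Gamma\backslash N$. The formula
$$g=dr^2+f^2ds_m^2+\hat g_r$$
defines a smooth complete metric on $\R^{m+1}\times\Gamma\backslash N$, whose fundamental group is $\Gamma$. The level sets of $r$ have diameter $O(\sqrt r)$, and $r$ differs from the distance to a point by a bounded amount. So (\ref{sublinear}) holds.

Let $B=\sum k_jb_j$. As $\delta\to0$, we have $B\to\sum(j-1)k_j$. Since $k_2\ge1$, we can fix $\delta$ so small that
$$\tfrac m4>\sum_jk_jb_j(b_j+1),\qquad\tfrac m2-1-B\ge1 .$$
For a unit vector $v$ tangent to the sphere,
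\begin{align*}
\Ric(\partial_r,\partial_r)&=\frac{\frac m4(6+r^2)+B-r^2\sum k_jb_j(b_j+1)}{(1+r^2)^2}>0,\\
\Ric(v,v)&=\frac{6+r^2}{4(1+r^2)^2}+(m-1)\frac{1-f'^2}{f^2}+\frac{f'}f\cdot\frac{Br}{1+r^2}>0,
\end{align*}
where we used $0<f'\le1$.

Along $\Gamma\backslash N$, the Ricci tensor of $g$ is that of $\hat g_r$ plus a diagonal tensor. Its eigenvalue on $V_j$ is
$$\frac{b_j\big(1+m+(\frac m2-1-B)r^2\big)}{(1+r^2)^2}\ge\frac\delta{1+r^2}.$$
The bracket $[V_i,V_j]$ has components only in the $V_l$ with $l\ge i+j$, and for these $h_l/(h_ih_j)\le\lambda(1+r^2)^{-1/2}$. Hence $|\Ric_{\hat g_r}|\le C\lambda^2/(1+r^2)$, and the sum is positive for small $\lambda$.

It remains to check the mixed terms. Those involving the sphere vanish by symmetry. Let $X_a$ be a left-invariant orthonormal frame adapted to $\bigoplus V_j$. By the Codazzi equation, $\Ric(\partial_r,X_b)$ is a linear combination of the numbers $\langle[X_b,X_a],X_a\rangle$. These vanish, because $\mathrm{ad}_{X_b}$ maps $\fn_j$ into $\fn_{j+1}$. Therefore $\Ric>0$.
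\end{proof}

\end{document}
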